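\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[An optimal lower bound for log canonical thresholds]{An optimal lower bound for log canonical thresholds of linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

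\begin{abstract}
Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n$, and let $L$ be a nef and big Cartier divisor with $L-(K_X+B)$ nef. We prove that every effective $\bQ$-divisor $D\sim_\bQ L$ has log canonical threshold at least $c_n\epsilon^n/L^n$, with $c_n>0$ effectively computable. We also prove that an $\epsilon$-lc Fano $n$-fold satisfies $\alpha(X)\cdot(-K_X)^n\geq c'_n\epsilon^n$. Both bounds are sharp up to the constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\bC$, and all boundaries have rational coefficients.

The central step in Birkar's proof of the Borisov--Alexeev--Borisov conjecture is his theorem on singularities of linear systems \cite[Theorem~1.8]{Bir21}. It says that on an $\epsilon$-lc pair of bounded degree, the log canonical thresholds of divisors of bounded degree stay away from zero. It does not say how the bound depends on $\epsilon$ or on the degree.

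This dependence governs the explicit geometry of Fano varieties. Ambro \cite{Amb16} found the sharp bound for anti-canonical systems of toric log Fano pairs; its order is $\epsilon^{2^n-1}$ in dimension $n$. Jiang and Zou \cite{JZ} proved the bound $3\epsilon^3/400$ on surfaces, and deduced that an $\epsilon$-klt Fano $3$-fold has volume less than $3200/\epsilon^4$ when $\epsilon<1/3$. Recently Bie, Du and Yu \cite{BDY}, building on a projection method of Jiao \cite{Jiao}, obtained in every dimension the order $\epsilon^{2^n-1}$ for anti-canonical thresholds and the order $\epsilon^{-(2^n-n-1)}$ for anti-canonical volumes. In that method the exponent doubles with each projection.

We show that the true exponent for linear systems is $n$, and that the degree enters linearly. No Fano assumption is needed.

\begin{thm}\label{mainthm}
For every positive integer $n$ there is an effectively computable $c_n>0$ with the following property. Let $0<\epsilon\leq1$, let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n$, and let $L$ be a nef and big Cartier divisor such that $L-(K_X+B)$ is nef. Then for every effective $\bQ$-divisor $D\sim_\bQ L$,
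$$\lct(X,B;D)\geq c_n\frac{\epsilon^n}{L^n}.$$
\end{thm}

On a Fano variety the Cartier assumption can be removed. Let $\alpha(X)$ denote the infimum of $\lct(X,0;D)$ over all effective $D\sim_\bQ-K_X$.

\begin{thm}\label{fanothm}
For every positive integer $n$ there is $c_n'>0$ such that, for $0<\epsilon\le1$, every $\epsilon$-lc Fano variety $X$ of dimension $n$ satisfies
$$\alpha(X)\cdot(-K_X)^n\geq c'_n\,\epsilon^n.$$
\end{thm}

Thus $\alpha(X)$ can be much smaller than $\epsilon^n$ only when the volume is correspondingly large. This accounts for the difference $n$ between the two exponents in \cite{BDY}.

Because Theorem~\ref{mainthm} is linear in the degree, its proof also applies to fibres. This gives the optimal order in the polarised form of Shokurov's conjecture over curves (see \cite{BirFib} for the qualitative theory).

\begin{thm}\label{fibthm}
For every $n\geq2$ there is an effectively computable $c''_n>0$ with the following property. Let $0<\epsilon\leq1$, let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n$, and let $f\colon X\to Z$ be a contraction onto a smooth curve with $K_X+B\sim_{\bQ,Z}0$. Let $A$ be an $f$-ample $\bQ$-Cartier Weil divisor whose restriction to a general fibre $F$ defines a generically finite map. Then for every $z\in Z$,
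$$\lct(X,B;f^*z)\geq c_n''\frac{\epsilon^n}{A^{n-1}\cdot F}.$$
\end{thm}

In Corollary~\ref{volcor} we apply Theorem~\ref{mainthm} to volumes: for fibrations over $\bP^1$ with canonical Fano fibres, the exponent $2^n-n-1$ drops to $n-1$.

The next two examples show that the three theorems are sharp up to the constants. Fix integers $n,q\geq2$.

\begin{example}\label{ex1}
Let $X=\bP^1\times\bP^{n-1}$, with affine coordinates $x_1$ and $x_2,\dots,x_n$. Put
$$v=(1,\ 2+q^{-1},\ \dots,\ 2+q^{-(n-1)}),\qquad c=\textstyle\sum v_i-q^{-n}<2n.$$
For $k$ sufficiently divisible, let $\mathfrak a=(x_1^{k/v_1},\dots,x_n^{k/v_n})$, cosupported at the origin. Then $\mathfrak a\otimes\OO(k,k/2)$ is globally generated. Let $B$ be $c/k$ times the average of many general members of this system, plus a general divisor of bidegree $(0,n-c/2)$ with small coefficients. So $K_X+B$ has bidegree $(c-2,0)$.

For $0\neq\xi\in\bZ_{\geq0}^n$, put $\tau=\min\xi_i/v_i$. The monomial valuation with weights $\xi$ has log discrepancy $\|\xi-\tau v\|_1+q^{-n}\tau$. The line $\bR v$ is cut out by the integral forms
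$$q(\xi_2-2\xi_1)-\xi_1,\qquad q(\xi_{i+1}-2\xi_1)-(\xi_i-2\xi_1)\quad(2\leq i<n).$$
So either $\|\xi-\tau v\|_1\geq1/(2q+1)$, or $\xi=\tau v$ with $\tau\geq q^{n-1}$. A toric log resolution of $\mathfrak a$ now shows that $(X,B)$ is $\frac1{2q+1}$-lc. Taking $\xi\in\bR v$ shows that the fibre $\{x_1=0\}$ has threshold at most $q^{-n}$. Hence Theorem~\ref{fibthm} is sharp. For any integer $V\geq2n$, the divisor $L=\OO(V,1)$ has $L^n=nV$ and a member of threshold at most $q^{-n}/V$. Hence Theorem~\ref{mainthm} is sharp in $\epsilon$ and $L^n$ simultaneously.
\end{example}

\begin{example}\label{ex2}
Let $X$ be the toric variety with the fan of $(\bP^1)^n$ and the lattice $\bZ^n+\bZ\cdot\frac{1}{q^n+1}(1,q,\dots,q^{n-1})$. It is Fano, with $(-K_X)^n=2^nn!/(q^n+1)$ and $\alpha(X)\leq1$. Its toric log discrepancy function is $\|\xi\|_1$. The forms $q\xi_i-\xi_{i+1}$ for $i<n$ and $q\xi_n+\xi_1$ are independent and integral on the lattice, so $X$ is $\frac1q$-lc. Hence Theorem~\ref{fanothm} is sharp.
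\end{example}

\begin{remark}\label{rem:idea}
We describe the proof and its sources. In the toric case \cite{BB,Amb16}, one approximates a valuation computing a small threshold by a short lattice vector, and finds a divisor with small log discrepancy. On a general variety such approximation is familiar inside a fixed cone of monomial valuations (see e.g.\ \cite{LX}), but the cone may be too thin to contain a short vector. We prove an approximation theorem with the same bound as in the toric case (Theorem~\ref{approx}). It has two ingredients.

First, the divisor computing the threshold is monomial with respect to functions of bounded degree (Proposition~\ref{coord}). This is an effective counterpart of the quasi-monomiality of valuations computing thresholds, for which see \cite{Xu,Zhou}.

Second, we move along a straight line in the skeleton of the associated logarithmic form (cf.\ \cite{MN}). If a wall has a long normal vector, the lattice continues across it unchanged, because otherwise there would be too many adjoint forms (Lemma~\ref{wall}). If the normal vector is short, integrality prevents us from crossing the wall at all.

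The construction of forms from interior lattice points goes back to Khovanskii \cite{Kho}. The triangulation count in Lemma~\ref{indep} is that of Matolcsi and Ruzsa \cite{MR}.
\end{remark}

\begin{remark}\label{rem:compare}
In \cite[Theorem~1.8]{Bir21} the polarisation is very ample and the boundary is bounded by a pseudo-effectivity condition. We allow nef and big polarisations but impose a nefness condition, so that theorem is not literally a special case of ours.

The proofs of Theorems~\ref{mainthm} and~\ref{fibthm} use no minimal model program, complements, or boundedness of Fano varieties. They give constants of size $(n+1)^{-O(n^5)}$, which we have not tried to optimise. Theorem~\ref{fanothm} uses results of Birkar, and we give no value for $c_n'$.

On the Hirzebruch surface $\mathbb F_e$ with $e\leq2/\epsilon$, the sum $L$ of $-K$ and $e$ fibres is ample, with $L^2=4e+8$. So Theorem~\ref{mainthm} recovers the order $\epsilon^3$ of \cite[Theorem~3.1]{JZ}.
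\end{remark}

\section{Preliminaries}

\subsection{Pairs and valuations}
Our terminology follows \cite{KM}. In a \emph{sub-pair} the boundary may have arbitrary rational coefficients. A \emph{divisorial valuation} is $w=k\ord_F$, where $F$ is a prime divisor over $X$ and $k$ is a positive \emph{integer}. Its log discrepancy is $a(w,X,B)=k\,a(F,X,B)$. Thus $(X,B)$ is $\epsilon$-lc exactly when $a(w,X,B)\geq\epsilon$ for all such $w$.

Valuations are evaluated on $\bQ$-Cartier divisors through local equations at the centre. We write $|L|_\bQ$ for the set of effective $\bQ$-divisors $G\sim_\bQ L$.

\subsection{Flags and Okounkov bodies}
Let $Y$ be smooth and projective with function field $K$. A \emph{flag} of length $r$ is a chain $Y=Y_0\supset\dots\supset Y_r$ in which each $Y_j$ is a smooth prime divisor on $Y_{j-1}$. It is \emph{complete} if $Y_r$ is a point. Choose $z_j\in K$ restricting successively to a uniformiser of $Y_j$ in $Y_{j-1}$. The valuation $\nu\colon K^*\to\bZ^r$ of the flag is defined by requiring that $fz^{-\nu(f)}$ restrict successively to a nonzero rational function on $Y_r$.

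Let $X$ be normal and projective of dimension $n$. Let $\nu$ be any valuation of $\bC(X)/\bC$ whose value group is a lattice of rank $n$. Then $\nu$ takes exactly $\dim W$ values on the nonzero elements of a finite-dimensional subspace $W$. For a nef and big $\bQ$-Cartier divisor $L$, let $\Delta_\nu(L)$ be the closure of $\nu(|L|_\bQ)$. By \cite{LM,KK,Bou}, it is a convex body with
\begin{equation}\label{okvol}
\operatorname{vol}\Delta_\nu(L)=L^n/n!,
\end{equation}
where the value lattice is given covolume one. It contains $0$, since $L$ is $\bQ$-linearly equivalent to an ample divisor plus an arbitrarily small multiple of a fixed effective divisor.

\subsection{Lifting sections along flags}
We write the $\bQ$-vector space $K^*\otimes\bQ$ multiplicatively. A \emph{polytope} $P$ in it is the set of rational convex combinations of finitely many elements. Put $w(P)=\min_{h\in P}w(h)$. We call $P$ \emph{big} if suitable powers of quotients of its elements give $\dim Y$ algebraically independent functions. For a $\bQ$-divisor $\Gamma$ on $Y$, let $I(\Gamma,P)$ be the vector space of $f\in K$ such that
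\begin{equation}\label{integ}
w(f)+a(w,Y,\Gamma)>w(P)
\end{equation}
for every divisorial valuation $w$. When $Y$ is a point, this space is $\bC$.

\begin{lem}\label{ext}
Let $S$ be a smooth prime divisor with coefficient one in $\Gamma$, and put $\Gamma_S=(\Gamma-S)|_S$. Suppose that $\ord_S(P)=0$, and let $P_S$ consist of the restrictions of the elements of $P$ of order zero. Assume that $-(K_Y+\Gamma)$ is nef, and that either it or $P$ is big. Then every nonzero element of $I(\Gamma_S,P_S)$ is the restriction of some $f\in K$ satisfying \eqref{integ} for all $w$ not proportional to $\ord_S$.
\end{lem}

\begin{proof}
On a sufficiently high log resolution $Y'\to Y$ there is a semiample $\bQ$-divisor $A$ with $w(A)=-w(P)$ for all $w$. It is big if $P$ is. Its restriction to the strict transform $S'$ is related to $P_S$ in the same way.

Let $\Gamma'$ be the crepant pull-back of $\Gamma$, and write $\Gamma'-A=S'+\Theta$, with simple normal crossing support. Then
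$$-\lfloor\Theta\rfloor-S'=K_{Y'}+\{\Theta\}+(A-K_{Y'}-\Gamma'),$$
and the last term is nef and big. By Kawamata--Viehweg vanishing,
$$H^0(Y',-\lfloor\Theta\rfloor)\to H^0(S',-\lfloor\Theta\rfloor|_{S'})$$
is surjective. The target contains $I(\Gamma_S,P_S)$. For a lift $f$ we have $\Theta-\Div f\leq\{\Theta\}$, so $(Y',S'+\Theta-\Div f)$ has positive log discrepancy at every prime divisor over $Y'$ other than $S'$. This is \eqref{integ}.
\end{proof}

Call a flag \emph{adapted} to $\Gamma=\Gamma_0$ if, successively, $Y_j$ has coefficient one in $\Gamma_{j-1}$, where $\Gamma_j=(\Gamma_{j-1}-Y_j)|_{Y_j}$. Let $P_j$ be the polytope on $Y_j$ obtained by restricting those elements of $P$ on which the first $j$ coordinates of $\nu$ vanish.

\begin{lem}\label{flag}
Take a flag of length $r$ adapted to $\Gamma$, with $0$ in the interior of the convex hull of $\nu(P)$ in $\bR^r$. Assume one of the following:
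\begin{enumerate}
\item[(a)] $-(K_Y+\Gamma)$ is nef, and its restriction to each $Y_j$ with $j<r$ is big;
\item[(b)] $K_Y+\Gamma\sim0$, and the flag extends to a complete flag whose valuation maps $P$ to a set of affine dimension $\dim Y$.
\end{enumerate}
If $I(\Gamma_r,P_r)\neq0$, then there is $f\in I(\Gamma,P)$ with $\nu(f)=0$.
\end{lem}

\begin{proof}
The function $\ord_{Y_{j+1}}$ takes both signs on $P_j$. Apply Lemma~\ref{ext} to $Y_{j+1}\subset Y_j$ and the polytope $P_j^+=\{h\in P_j:\ord_{Y_{j+1}}h\geq0\}$. In case (b) this polytope is big, since its image under the rest of the complete flag has dimension $\dim Y_j$.

We have $w(P_j^+)\geq w(P_j)$ for all $w$, with strict inequality for $w=\ord_{Y_{j+1}}$. So each nonzero element of $I(\Gamma_{j+1},P_{j+1})$ lifts to $I(\Gamma_j,P_j)$. Conclude by descending induction on $j$.
\end{proof}

\section{An approximation theorem for valuations}

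This section is devoted to the following statement, from which all our results follow.

\begin{thm}\label{approx}
For every $n$ there is an effectively computable $C(n)$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$. Suppose that
\begin{itemize}
\item $L$ is a nef and big $\bQ$-Cartier Weil divisor, $|L|$ defines a generically finite map, and $L-(K_X+B)$ is nef;
\item $D\neq0$ is an effective nef $\bQ$-Cartier $\bQ$-divisor, with $\lambda=\lct(X,B;D)$;
\item $H$ is a base point free Cartier divisor, possibly zero, such that $|L-H|\neq\emptyset$ and $H-(K_X+B+\lambda'D)$ is nef for some $\lambda'>\lambda$.
\end{itemize}
Then there is a prime divisor $E$ over $X$ computing $\lambda$ such that, for every $0<\theta\leq1$, there are a divisorial valuation $w$ and a real number $t>0$ satisfying the following.
\begin{enumerate}
\item For every $G\in|L|_\bQ$,
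$$t\ord_EG\leq C(n)\frac{L^n}{\theta^{n-1}}\qquad\text{and}\qquad|w(G)-t\ord_EG|\leq\theta.$$
\item For every pair $(X,B')$ with $L-(K_X+B')$ nef,
$$|a(w,X,B')-t\,a(E,X,B')|\leq\theta.$$
\end{enumerate}
\end{thm}

We keep these hypotheses throughout the section. We may assume that $L\geq0$ and that $H$ is general in its linear system. Put $K=\bC(X)$, $V=L^n$ and $R_m=H^0(X,mL)\subset K$, so that $1\in R_1\subset R_2\subset\cdots$. Fix also $Q\in|2L-(K_X+B)|_\bQ$.

\subsection{Logarithmic forms}
For algebraically independent $g_1,\dots,g_n\in K$, put
$$\omega_g=d\log g_1\wedge\dots\wedge d\log g_n.$$
This form has only simple poles. A \emph{good model} is a resolution $Y\to X$ on which the supports of $\Div\omega_g$ and all $\Div g_i$ together have simple normal crossings. A \emph{stratum} is a component of an intersection of polar divisors of $\omega_g$, and a \emph{corner} is a stratum of dimension zero.

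Write $F(g)=(\ord_Fg_1,\dots,\ord_Fg_n)$. If a corner $p$ lies on the polar divisors $E_1,\dots,E_n$, let $N_p\subset\bZ^n$ and $\sigma_p\subset\bR^n$ be the group and the cone generated by the vectors $E_i(g)$.

\begin{lem}\label{strata}
\begin{enumerate}
\item Let $Z$ be a stratum cut out by $E_1,\dots,E_j$. The vectors $E_i(g)$ are linearly independent. The iterated residue of $\omega_g$ on $Z$ is a nonzero constant times $d\log h_1\wedge\dots\wedge d\log h_{n-j}\neq0$, where the $h_i$ are monomials in $g$ of order zero along $E_1,\dots,E_j$. Moreover, $Z$ contains a corner.
\item Let $\nu$ be the valuation of a complete flag $Y_\bullet$ on some resolution of $X$, and suppose that the $\nu(g_i)$ are linearly independent. Then on any good model dominating that resolution, the strict transform of $Y_1$ is a polar divisor, and it contains a corner $p$ with $[\bZ^n:N_p]=|\det(\nu(g_i))|$.
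\end{enumerate}
\end{lem}

\begin{proof}
(1) Replace the $g_i$ by independent monomials $g_i'$ of which the last $n-j$ have order zero along $E_1,\dots,E_j$. This multiplies $\omega_g$ by a nonzero constant. The residue of the new form is
$$\pm\det(\ord_{E_i}g'_l)_{i,l\leq j}\;d\log g'_{j+1}\wedge\dots\wedge d\log g_n'.$$
It is nonzero because $\Div\omega_g$ has simple normal crossings.

If $\dim Z>0$, this residue has a pole at any divisor over $Z$ lying above the divisor $\{g_n'=0\}$ of $(\bP^1)^{n-j}$. So it is not holomorphic on $Z$, and $Z$ meets another polar divisor.

(2) Choose the $g_i'$ so that the matrix $(\nu(g_i'))$ is triangular. The same computation shows, step by step, that the strict transform of $Y_j$ inside that of $Y_{j-1}$ is a pole of the residue. Hence these strict transforms are strata, ending at a corner $p$. The values under $\nu$ of local equations of the polar divisors at $p$ form a basis of $\bZ^n$, which gives the index.
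\end{proof}

\subsection{Coordinates of bounded degree}

\begin{lem}\label{indep}
There are an integer $m$ depending only on $n$, a prime divisor $E$ computing $\lambda$, and algebraically independent $g_1,\dots,g_n\in R_m$ such that $\omega_g$ has a pole along $E$.
\end{lem}

\begin{proof}
\emph{Step 1: the choice of $E$.}
Take a log resolution $\pi\colon Y\to X$ with $\pi^*L\sim_\bQ A+F$, where $A$ is ample and $F\geq0$. Write $K_Y+B_Y=\pi^*(K_X+B)$. We may assume that all components of
$$\Gamma=B_Y+s\,\pi^*D-\pi^*H+\eta(F-\pi^*L)$$
have simple normal crossings. Here $\eta>0$ is small and rational, and $s$ is the largest number for which all coefficients are at most one.

As $\eta\to0$ we have $s\to\lambda$. So for small $\eta$ we have $0<s<\lambda'$, every component with coefficient one computes $\lambda$, and
$$-(K_Y+\Gamma)\sim_\bQ\pi^*(H-K_X-B-sD)+\eta A$$
is ample. Keep one such component $E$, and slightly lower the coefficients of the others. For every prime divisor $T$ on $X$,
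\begin{equation}\label{coef}
a(T,Y,\Gamma)\leq1+\mult_T(H+L).
\end{equation}

Let $x$ be the coordinate on $\bP^1$. Blow up $E\times\{0\}$ in $Y\times\bP^1$ to get $\widetilde Y$, with exceptional divisor $S$. Take the crepant pull-back of $\Gamma\times\bP^1+Y\times\{0\}$, and subtract a small multiple of the sum of the strict transforms of $E\times\bP^1$ and $Y\times\{0\}$. Call the result $\widetilde\Gamma$. That sum is a pull-back minus $2S$, so $-(K_{\widetilde Y}+\widetilde\Gamma)$ is ample. The only component with coefficient one is $S$, so $(S,\Gamma_S)$ is sub-klt, where $\Gamma_S=(\widetilde\Gamma-S)|_S$.

Let $\overline R_m\subset\bC(S)$ be spanned by the restrictions of $fx^{-\ord_Ef}$ for $0\ne f\in R_m$. This is the graded space of $R_m$ for the filtration by $\ord_E$. Thus
$$\dim\overline R_m=\dim R_m,\qquad \overline R_m\overline R_{m'}\subset\overline R_{m+m'}.$$
Let $r(m)\geq1$ be the transcendence degree of the field $\bC(\overline R_m)$.

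\medskip
\emph{Step 2: if $r(km)=r(m)<n$, then}
\begin{equation}\label{upper}
\dim R_{km}\leq k^{n-1}\dim R_{(n+3)m}.
\end{equation}

Put $r=r(m)$. Choose algebraically independent $z_1,\dots,z_r\in\overline R_m$, and a log resolution $S'\to S$ on which they are morphisms to $\bP^1$. Let $\Gamma_{S'}$ be the crepant pull-back of $\Gamma_S$. Subtract constants so that the $z_j$ vanish at a general point of $S'$. The components of $\{z_1=\dots=z_j=0\}$ through this point form a flag adapted to
$$\Gamma'=\Gamma_{S'}+\Div(z_1\cdots z_r).$$
Condition (a) of Lemma~\ref{flag} holds. The last member of the flag is a component of a general fibre, so the sub-pair induced on it is sub-klt.

The valuation $\nu$ of this flag has rank $r$ on $\bC(\overline R_{km})$, so its residue field there is $\bC$. Hence $U=\nu(\overline R_{km}\setminus\{0\})$ has $\dim R_{km}$ elements. Choose $h_u\in R_{km}\otimes\bC[x^{\pm1}]$, of order zero along $S$, whose restriction lies in $\overline R_{km}$ and has value $u\in U$. Let $P$ be the polytope generated by the $h_u^{(n+1)/k}$, and let $\Pi$ be the convex hull of $U/k$.

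Let $a$ be an interior lattice point of $(n+1)\Pi$. Apply Lemma~\ref{flag} to $\Gamma'$ and $z^{-a}P_S$. On the last member of the flag the polytope consists of constants, so the space there contains $1$. Multiplying the resulting function by $z^a/(z_1\cdots z_r)$ gives an element of $I(\Gamma_S,P_S)$ with value $a-(1,\dots,1)$.

Lift this element to $f_a\in K(x)$ by Lemma~\ref{ext}. By \eqref{coef}, and because orders of vanishing are integers,
$$f_a\in H^0\bigl(X,H+L+(n+1)mL\bigr)\otimes\bC(x).$$
This space has dimension at most $\dim R_{(n+3)m}$. The $f_a$ are linearly independent over $\bC(x)$, as their restrictions to $S$ are linearly independent over $\bC$.

Since $1,z_j^k\in\overline R_{km}$, the polytope $\Pi$ contains the standard simplex. So for $u\in U$, the lattice point
$$\lfloor u/k\rfloor+(1,\dots,1)\in\Pi+(0,1]^r$$
is interior to $(r+2)\Pi\subset(n+1)\Pi$. At most $k^r$ elements of $U$ give the same point. This proves \eqref{upper}.

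\medskip
\emph{Step 3: conclusion.}
For positive integers $j,l$ we claim that
\begin{equation}\label{lower}
\dim R_{jl}\geq\frac1{n+1}\binom{j-1}{n}\dim R_l.
\end{equation}
Take a complete flag at a general point, with local coordinates in $R_1$. The values of $R_l$ then affinely span $\bR^n$. Triangulate their convex hull using all of them as vertices. There are at least $\dim R_l/(n+1)$ simplices of dimension $n$. Each gives $\binom{j-1}n$ sums of $j$ vertices in which every vertex occurs. All these sums are distinct values of $R_{jl}$, which proves \eqref{lower}.

Take $j=(2n+6)^{2n}$ and $k=(n+3)j$. Then $\binom{j-1}n>(n+1)k^{n-1}$, so \eqref{lower} with $l=(n+3)m$ contradicts \eqref{upper}. Therefore $r(km)>r(m)$ whenever $r(m)<n$, and $r(m)=n$ for $m=k^{n-1}$.

Choose $g_1,\dots,g_n\in R_m$ such that the $g_ix^{-\ord_Eg_i}$ are algebraically independent on $S$. The orders $\ord_Eg_i$ are not all zero, since $\dim E=n-1$. Any $n-1$ independent monomials in $g$ of order zero are algebraically independent on $E$. So $\omega_g$ has nonzero residue along $E$.
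\end{proof}

We now improve these coordinates so that their lattice detects the volume.

\begin{prop}\label{coord}
There is an integer $M$, depending only on $n$, for which one can find
\begin{itemize}
\item algebraically independent $g_1,\dots,g_n\in K$ and effective Weil divisors $G_0,\dots,G_n$ on $X$ with $\Div g_i=G_i-G_0$ and
$$D_i:=G_i+B+Q\in|ML|_\bQ;$$
\item a good model on which $E$ is a polar divisor of $\omega_g$, and a corner $p_0\in E$ with $[\bZ^n:N_{p_0}]\geq n^{-n}V$.
\end{itemize}
\end{prop}

\begin{proof}
Denote the functions of Lemma~\ref{indep} by $g_i'\in R_m$, and put $\omega'=\omega_{g'}$. By Lemma~\ref{strata}(1), a good model carries a complete flag of strata starting with $E$. If $\nu$ is its valuation, the vectors $v_i=\nu(g_i')$ are independent.

Let $\Delta=\Delta_\nu(L)-\nu(L)$, the closure of $\bigcup_k\frac1k\nu(R_k\setminus\{0\})$. Then $m\Delta$ contains $0,v_1,\dots,v_n$. Put $l=1+(3n+1)m$, and let $U$ be the set of interior lattice points of $l\Delta$.

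For $a\in\Delta$, the point $a+2\sum v_i$ lies in a fundamental cell of the lattice $\sum\bZ v_i$. The vertices of this cell lie in $a+\sum[1,3]v_i$, hence in $U$. So the convex hull of $U$ contains a translate of $\Delta$. A simplex of largest volume in a convex body has at least $n^{-n}$ times the volume of the body. By \eqref{okvol}, there are $u_0,\dots,u_n\in U$ with
$$|\det(u_i-u_0)|\geq n^{-n}V.$$

Choose a polytope $P$, generated by elements $h^{l/k}$ with $h\in R_k$, such that all $u_i$ are interior to the convex hull of $\nu(P)$. Apply Lemma~\ref{flag}(b) to $-\Div\omega'$ and $z^{-u_i}P$. We get $f_i\in I(-\Div\omega',P)$ with $\nu(f_i)=u_i$. At prime divisors of $X$, inequality \eqref{integ} gives
$$G_i:=\Div_X(f_i\omega')+lL\geq0.$$
Take $g_i=f_i/f_0$ and $M=l+2$, and apply Lemma~\ref{strata}(2).
\end{proof}

\subsection{Crossing walls}
Fix the data of Proposition~\ref{coord}. Put $\omega=\omega_g$ and $K_X=\Div_X\omega$. Let $N=N_{p_0}$ and $d=[\bZ^n:N]$. The dual lattice $N^\vee\subset\bQ^n$ contains $\bZ^n$ with index $d$. Call a corner $p$ \emph{admissible} if $N_p=N$.

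For $\gamma=\sum c_iE_i(g)\in\sigma_p$, let $w_{p,\gamma}$ be the monomial valuation at $p$ with weights $c_i$. If $0\neq\gamma\in N_p$, then $w_{p,\gamma}$ is a divisorial valuation in our sense. It is an lc place of $(Y,-\Div\omega)$, so for any pair $(X,B')$,
\begin{equation}\label{discr}
a(w_{p,\gamma},X,B')=-w_{p,\gamma}(K_X+B').
\end{equation}

Call $\gamma$ \emph{generic} if its coordinates are linearly independent over $\bQ$. If $p$ is admissible and $\gamma\in\sigma_p$ is generic, then $w_{p,\gamma}=\langle\gamma,\nu(\cdot)\rangle$ for a surjective valuation $\nu\colon K^*\to N^\vee$. Under $\nu$, the $g_i$ map to the standard basis. For a $\bQ$-Cartier divisor $G$, the function $\gamma\mapsto w_{p,\gamma}(G)$ is continuous and piecewise linear on $\sigma_p$, with gradient $\nu(G)$ at a generic point.

Define
$$C_1=n^nM^{n-1},\quad C_2=(2n+4)MC_1,\quad C_3=\bigl(2(4nM+2)C_1+1\bigr)^n.$$

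\begin{lem}\label{bounds}
Let $\nu$ be as above. Then:
\begin{enumerate}
\item $d\leq M^nV$, and $\|\nu(G)\|_\infty\leq C_1$ for all $G\in|L|_\bQ$;
\item $\|\nu(K_X+B')\|_\infty\leq C_2$ for every pair $(X,B')$ with $L-(K_X+B')$ nef;
\item $h^0\bigl(X,K_X+2\sum_{i=1}^n(G_0+G_i)\bigr)\leq C_3d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{okvol}, the Euclidean volume of $\Delta_\nu(L)$ is $V/(n!\,d)\leq n^n/n!$. The points $\nu(D_i)/M$ in this body span a translate of $1/M$ times the standard simplex. Hence $d\leq M^nV$.

Suppose the body has width $\ell$ in the $i$-th coordinate. Taking cones over the facet of this simplex orthogonal to the $i$-th axis shows that its volume is at least $\ell M^{1-n}/n!$. So $\ell\leq C_1$. Finally, the body contains $0$.

(2) On $X$, the poles of $\omega$ are simple and lie in $\sum G_i$. So $J=K_X+B'+\sum_{i=0}^nD_i$ is effective. The divisor $2L-(K_X+B')$ is nef and big, so it has effective representatives $Q'$ with $\nu(Q')$ arbitrarily close to $0$. Applying (1) to a multiple of $J+Q'$ gives
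$$\|\nu(J)\|_\infty\leq((n+1)M+2)C_1.$$
Now use $\|\nu(D_i)\|_\infty\leq MC_1$.

(3) For a nonzero $f$ in this space,
$$\Div f+K_X+B+Q+2\sum_{i=1}^n(D_0+D_i)\in|(4nM+2)L|_\bQ.$$
By (1), $\nu(f)$ lies in a fixed cube of side $2(4nM+2)C_1$. This cube contains at most $C_3d$ points of $N^\vee$.
\end{proof}

\begin{lem}\label{wall}
Let $n\geq2$. Let $p$ be an admissible corner, lying on $E_1,\dots,E_n$, and let $Z$ be the component of $E_1\cap\dots\cap E_{n-1}$ through $p$. Define $u\in N^\vee$ by $\langle E_i(g),u\rangle=0$ for $i<n$ and $\langle E_n(g),u\rangle=1$. Suppose that $\|u\|_1>4C_3$.

Then $Z$ contains exactly one other corner $p'$. It is admissible, and $\sigma_p$, $\sigma_{p'}$ lie on opposite sides of their common facet.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_{n-1}\in K$ be local equations of $E_1,\dots,E_{n-1}$ at $p$. For $a\in\bR^n$, put
$$\bar a=(\langle E_1(g),a\rangle,\dots,\langle E_{n-1}(g),a\rangle).$$
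This projection identifies $N^\vee/\bZ u$ with $\bZ^{n-1}$. For $a\in\bQ^n$ with $\bar a\in\bZ^{n-1}$, define a $\bQ$-divisor of degree zero on the curve $Z$ by
$$\Theta(a)=\Div\bigl((g^az^{-\bar a})|_Z\bigr).$$
By Lemma~\ref{strata}(1), the residue of $\omega$ on $Z$ is a nonzero multiple of $d\log g^u$. So the support of $\Theta(u)$ is exactly the set of corners on $Z$. In particular, there are at least two corners.

At a point which is not a corner, the coefficient of $\Theta(a)$ depends only on $\bar a$. Call $\bar a$ \emph{special} if at least three points of $Z$ are either corners or have non-integral coefficient in $\Theta(a)$.

\medskip
\emph{Step 1: special weights give forms.}
Let $\Pi$ be the projection of $[-\frac12,\frac12]^n$, and let $P=\{g^b:b\in[-2,2]^n\cap\bQ^n\}$. Let $\bar\nu$ be the valuation of the flag of strata cut out successively by $E_1,\dots,E_{n-1}$ and ending at $Z$. We show that if $\bar a\in3\Pi$ is special, then $\bar a$ or $-\bar a$ is a value of $\bar\nu$ on $I(-\Div\omega,P)$.

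Choose a rational lift $a\in[-\frac32,\frac32]^n$, and a rational $\eta>0$ with $a\pm\eta u\in[-2,2]^n$. Let $\Xi$ be obtained from $\eta\Theta(u)$ by taking absolute values of coefficients. The divisor
$$\lceil\Xi-\Theta(a)\rceil+\lceil\Xi+\Theta(a)\rceil$$
is effective, and its support contains all corners and all non-integral points of $\Theta(a)$. So, after changing the sign of $a$ if necessary, $\deg\lceil\Xi-\Theta(a)\rceil\geq2$. By Riemann--Roch,
$$H^0\bigl(Z,K_Z+\lceil\Xi-\Theta(a)\rceil\bigr)\neq0.$$

The polytope induced by $z^{-\bar a}P$ on $Z$ has elements with divisors $\Theta(a)\pm\eta\Theta(u)$. Hence, if $K_Z$ denotes the divisor of the residue of $\omega$, the space above lies in the space $I(\Gamma_{n-1},(z^{-\bar a}P)_{n-1})$ of Lemma~\ref{flag}, for $\Gamma=-\Div\omega$. Part (b) of that lemma, with the flag completed by $p$, gives the assertion.

By \eqref{integ}, $I(-\Div\omega,P)$ is contained in the space of Lemma~\ref{bounds}(3). Therefore
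\begin{equation}\label{special}
\#\{\text{special }\bar a\in3\Pi\}\leq2C_3d<\tfrac12d\|u\|_1.
\end{equation}

\medskip
\emph{Step 2: there are no special weights.}
Adding the segment $[0,u]$ to a unit cube increases its Euclidean volume by $\|u\|_1$. As $N^\vee$ has covolume $1/d$, the volume of $\Pi$ with respect to $\bZ^{n-1}$ is $d\|u\|_1$. By Blichfeldt's principle, $\Pi$ contains at least $d\|u\|_1$ points that are congruent modulo $\bZ^{n-1}$. So $2\Pi$ contains at least that many lattice points.

If $Z$ had three corners, all these points would be special, contrary to \eqref{special}. So there are just two corners, $p$ and $p'$.

Let $y\in Z$ be any other point. The coefficient of $\Theta(a)$ at $y$ defines a homomorphism $\chi\colon\bZ^{n-1}\to\bQ/\bZ$, which vanishes on the projection of $\bZ^n$. If $\chi\neq0$, then $\chi(\bar a_0)\neq0$ for some lattice point $\bar a_0\in\Pi$. For each lattice point $\bar a\in2\Pi$, one of $\bar a$ and $\bar a+\bar a_0$ is then special. This again contradicts \eqref{special}. So every $\Theta(a)$ is integral away from $p$ and $p'$.

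\medskip
\emph{Step 3: comparison of lattices.}
The lattice $N_p^\vee$ consists of those $a\in\bQ^n$ for which $\bar a\in\bZ^{n-1}$ and $\Theta(a)$ is integral at $p$. The same holds for $p'$, because changing the $z_i$ to local equations at $p'$ changes $\Theta(a)$ by an integral divisor. Since $\deg\Theta(a)=0$, the two conditions are equivalent. So $N_{p'}=N_p$.

Finally $\Theta(u)=p-p'$, so $u$ is negative on the interior of $\sigma_{p'}$.
\end{proof}

\subsection{Proof of Theorem~\ref{approx}}
Put $\kappa=\theta/(nC_2+4C_3+1)$ and $e=E(g)\in N$. Renumber the $g_i$ so that $|e_1|=\|e\|_\infty$. By Minkowski's theorem there is $0\neq\xi\in N$ with
$$|\xi_1|\leq d/\kappa^{n-1},\qquad|\xi_i-\xi_1e_i/e_1|\leq\kappa\quad(i\geq2).$$
Since $\kappa<1$, we have $\xi_1\neq0$. Choose the sign of $\xi$ so that $t=\xi_1/e_1>0$. Then
\begin{equation}\label{mink}
\|\xi-te\|_\infty\leq\kappa,\qquad t\|e\|_\infty\leq M^nV/\kappa^{n-1}.
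\end{equation}
By Lemma~\ref{bounds}(1) and continuity, $\ord_EG\leq nC_1\|e\|_\infty$ for $G\in|L|_\bQ$. This gives the first inequality of the theorem, with
$$C(n)=nC_1M^n(nC_2+4C_3+1)^{n-1}.$$

It remains to realise $\xi$ by a valuation. Call $0\neq u\in N^\vee$ \emph{short} if $\|u\|_1\leq4C_3$; there are finitely many such vectors. Take a small vector $\delta$ in the interior of $\sigma_{p_0}$, with direction so close to $e$ that no short $u$ has $\langle\delta,u\rangle>0>\langle e,u\rangle$. Let $\ell$ be the segment from $te+\delta$ to $\xi+\delta$. By avoiding a set of measure zero, we may assume that the ends of $\ell$ are generic and that $\ell$ meets no face of codimension at least two of any $\sigma_p$.

\emph{No short $u$ vanishes on $\ell$.} Indeed, we may assume that $\langle\delta,u\rangle>0$. Then $\langle e,u\rangle\geq0$, so $\langle\xi,u\rangle\geq-4C_3\kappa>-1$ by \eqref{mink}. But $\langle\xi,u\rangle$ is an integer, hence non-negative. So $u$ is positive at both ends of $\ell$.

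Follow $\ell$, starting in the interior of $\sigma_{p_0}$. Whenever it leaves the cone of an admissible corner, it does so through a facet whose primitive normal vector is not short. By Lemma~\ref{wall} it enters the cone of another admissible corner. (For $n=1$ the segment is a point.) On the common facet the two families of monomial valuations agree. There are finitely many cones, and by convexity none is entered twice. So we arrive at an admissible corner $p$ with $\xi+\delta\in\sigma_p$.

For a $\bQ$-Cartier divisor $G$, the values of these valuations on $G$ form a continuous piecewise linear function on $\ell$. All but countably many points of $\ell$ are generic. Suppose that $G\in|L|_\bQ$, or that $G=K_X+B'$ as in the theorem. Lemma~\ref{bounds} bounds the gradient, and we obtain
$$|w_{p,\xi+\delta}(G)-w_{p_0,te+\delta}(G)|\leq nC_2\kappa\leq\theta.$$

Let $\delta\to0$ along a sequence for which $p$ is constant. Then $\xi$ is a nonzero element of $\sigma_p\cap N_p$, so $w=w_{p,\xi}$ is a divisorial valuation, and $|w(G)-t\ord_EG|\leq\theta$. Together with \eqref{discr}, this completes the proof. \qed

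\section{Lower bounds for log canonical thresholds}

\subsection{Proofs of Theorems~\ref{mainthm} and~\ref{fibthm}}

\begin{prop}\label{basic}
In the setting of Theorem~\ref{approx}, suppose that $(X,B)$ is $\epsilon$-lc and that $G\geq bD$ for some $G\in|L|_\bQ$ and $b>0$. Then
$$\lambda\geq\frac{b\,\epsilon^n}{2^nC(n)L^n}.$$
\end{prop}

\begin{proof}
Take $\theta=\epsilon/2$. Since $a(w,X,B)\geq\epsilon$, we get
$$\frac\epsilon2\leq t\,a(E,X,B)=\lambda t\ord_ED\leq\frac\lambda b\,C(n)L^n\Bigl(\frac2\epsilon\Bigr)^{n-1}.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
As $L^n\geq1$ and we may take $c_n\leq1$, we can assume that $\lambda=\lct(X,B;D)<1$. The divisor $2L-(K_X+B)$ is nef and big. So by Koll\'ar's effective base point free theorem \cite[Theorem~1.1]{Kol}, $|bL|$ is free for $b=2(n+2)!(n+2)$. Apply Proposition~\ref{basic} with $bL$ in place of both $L$ and $H$, with $\lambda'=1$ and $G=bD$. This gives
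$$\lambda\geq\frac{\epsilon^n}{2^nb^{n-1}C(n)L^n}.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibthm}]
Let $D=f^*z$, so that $\lambda\leq1$. Fix an integer $k_0$ such that $H=k_0D$ is free, $H-(K_X+B+2D)$ is nef, and $|A+k_0D|\neq\emptyset$. For $k\gg0$, the divisor $L=A+kD$ satisfies the hypotheses of Theorem~\ref{approx} with $\lambda'=2$. Also $L^n=A^n+nk\,(A^{n-1}\cdot F)$. Apply Proposition~\ref{basic} with $b=k-k_0$, and let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{fanothm}}
An \emph{$l$-complement} of $X$ is a divisor $\Lambda$ with $l\Lambda\in|-lK_X|$ and $(X,\Lambda)$ lc. Its log discrepancies lie in $\frac1l\bZ_{\geq0}$. We use two known results.

\begin{enumerate}
\item[(I)] There is $l\geq2$, depending only on $n$, such that every klt Fano $n$-fold $X$ has an $l$-complement. Moreover, an lc place of any lc pair $(X,\Lambda')$ with $\Lambda'\in|-K_X|_\bQ$ is an lc place of some $l$-complement. See \cite[Theorem~1.7]{Bir19} and \cite[Theorem~3.5]{BLX}.
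\item[(II)] Given $n$ and $\eta>0$, there is a positive integer $m_0$ as follows. Let $Y$ be a projective $\eta$-lc $n$-fold. Let $A\geq0$ be a nef and big $\bQ$-divisor with nonzero coefficients at least $\eta$, such that $A-K_Y$ is pseudo-effective. Then $|\lfloor jA\rfloor|$ is birational for all integers $j\geq m_0$. See \cite[Theorem~4.2]{BirPol}.
\end{enumerate}

\begin{lem}\label{bir}
There is $b$, depending only on $n$, such that on every $\epsilon$-lc Fano $n$-fold, $|-mK_X|$ is birational for some $m$ with $2/\epsilon\leq m\leq b/\epsilon$.
\end{lem}

\begin{proof}
Let $\Lambda$ be an $l$-complement. By \cite[Corollary~1.4.3]{BCHM}, there is a $\bQ$-factorial model $\pi\colon Y\to X$ extracting exactly the exceptional divisors $F$ with $a(F,X,0)<1/l$. Then $Y$ is $\frac1l$-lc.

Each such $F$ has $a(F,X,\Lambda)=0$. So $-K_Y$ is $\bQ$-effective, and $\ord_F\Lambda=a(F,X,0)\geq\epsilon$. Thus (II) applies to $A=\lceil1/\epsilon\rceil\pi^*\Lambda$ with $\eta=1/l$. Take $m=lm_0\lceil1/\epsilon\rceil$.
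\end{proof}

\begin{proof}[Proof of Theorem~\ref{fanothm}]
Let $D\in|-K_X|_\bQ$ have threshold $\lambda$, and let $m$ be as in Lemma~\ref{bir}. Since $m^n(-K_X)^n\geq1$, we may assume that $\lambda<1$. Apply Theorem~\ref{approx} with
$$B=H=0,\qquad L=-mK_X,\qquad\lambda'=1,\qquad\theta=1/(2l).$$
The divisor $E$ is an lc place of $(X,\lambda D+(1-\lambda)D')$, where $D'\in|-K_X|_\bQ$ is general. By (I), it is an lc place of an $l$-complement $\Lambda$.

By Theorem~\ref{approx}(2), $a(w,X,\Lambda)\leq1/(2l)$, so this number is zero. Therefore
$$w(\Lambda)=a(w,X,0)\geq\epsilon,\qquad\ord_E\Lambda=a(E,X,0)=\lambda\ord_ED.$$
Applying Theorem~\ref{approx}(1) to $m\Lambda$ and to $mD$ gives
$$\epsilon\leq\lambda t\ord_ED+\frac\theta m\leq\lambda\,C(n)(2lm)^{n-1}(-K_X)^n+\frac\epsilon2.$$
As $m\leq b/\epsilon$, the theorem follows.
\end{proof}

\subsection{An application to anti-canonical volumes}
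We combine Theorem~\ref{mainthm} with the connectedness argument of Jiang \cite{Jiang}.

\begin{cor}\label{volcor}
Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n\geq2$, with $K_X$ $\bQ$-Cartier and $-(K_X+B)$ ample. Suppose that there is a contraction $X\to\bP^1$ whose general fibre $F$ is a Fano variety with canonical singularities. Then
$$\Vol(X,-K_X)\leq C/\epsilon^{n-1},$$
where $C$ depends only on $n$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{Bir21}, the Cartier index of $K_F$ and $(-K_F)^{n-1}$ are bounded in terms of $n$. So by Theorem~\ref{mainthm}, every member of $|-K_F|_\bQ$ has threshold at least $c\,\epsilon^{n-1}$ with respect to $(F,B|_F)$, where $c>0$ depends only on $n$.

Suppose that $\Vol(X,-K_X)>nk(-K_F)^{n-1}$ for a rational number $k>2$. Counting the conditions imposed by vanishing along $F$ gives $D\in|-K_X-kF|_\bQ$. For general fibres $F_1,F_2$, put
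$$B'=(1-\tfrac2k)B+\tfrac2kD+F_1+F_2.$$
Then $-(K_X+B')$ is ample. By Nadel vanishing, the non-klt locus of $(X,B')$ is connected, so it dominates $\bP^1$. Thus $(F,B|_F+\frac2kD|_F)$ is not klt for a general fibre $F$, and $2/k\geq c\,\epsilon^{n-1}$. This bounds $k$ as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amb16} F.~Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016).

\bibitem{BDY} P.~Bie, P.~Du, Z.~Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

\bibitem{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem{BirPol} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).

\bibitem{BirFib} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

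\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BLX} H.~Blum, Y.~Liu, C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem{BB} A.~A.~Borisov, L.~A.~Borisov, \emph{Singular toric Fano varieties}, Mat. Sb. 183 (1992).

\bibitem{Bou} S.~Boucksom, \emph{Corps d'Okounkov}, S\'eminaire Bourbaki, Ast\'erisque 361 (2014).

\bibitem{Jiang} C.~Jiang, \emph{Boundedness of anti-canonical volumes of singular log Fano threefolds}, arXiv:1411.6728.

\bibitem{JZ} C.~Jiang, Y.~Zou, \emph{An effective upper bound for anti-canonical volumes of singular Fano threefolds}, arXiv:2304.06347.

\bibitem{Jiao} Jiao, preprint, arXiv:2610.05638, as cited in \cite{BDY}.

\bibitem{KK} K.~Kaveh, A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

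\bibitem{Kho} A.~G.~Khovanskii, \emph{Newton polyhedra and the genus of complete intersections}, Funct. Anal. Appl. 12 (1978).

\bibitem{Kol} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LM} R.~Lazarsfeld, M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{LX} C.~Li, C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem{MR} M.~Matolcsi, I.~Z.~Ruzsa, \emph{Sumsets and the convex hull}, in Additive Number Theory, Springer, 2010.

\bibitem{MN} M.~Musta\c t\u a, J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem{Xu} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

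\bibitem{Zhou} \emph{Zhou valuations, asymptotic jumping numbers and quasi-monomiality}, preprint, arXiv:2612.49227.

\end{thebibliography}

\end{document}
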